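\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\fe}{\mathrm e}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dig}{dig}
\numberwithin{equation}{section}

\begin{document}

\title[Integrators of arbitrary order for KP-II and KdV]{Integrators of arbitrary order without loss of derivatives for the KP-II and KdV equations under rough data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $p$, we construct an explicit fully discrete integrator for the KP-II equation on the two-dimensional torus which has order $p$ in $H^\gamma$ for initial data in the same space $H^\gamma$. This holds for all $\gamma\ge0$ and data of any size, with no CFL condition. Up to logarithmic factors, the cost of a step is linear in the number of Fourier modes. The KdV equation is included as the case of data independent of $y$. The main ingredient is that every term of the Duhamel expansion can be evaluated in quasi-linear time. To prove this, we remove the oscillation by flows that commute with KP-II, and we give a multiscale FFT algorithm for their vector fields.
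\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kadomtsev--Petviashvili equation KP-II extends the Korteweg--de Vries (KdV) equation to shallow water waves that vary slowly in the transverse direction. We study its numerical solution on the torus:
\begin{equation}\label{model}
\left\{\begin{aligned}
&\partial_tu+\partial_x^3u+3\partial_x^{-1}\partial_y^2u=3\partial_x(u^2),\qquad t>0,\ (x,y)\in\T^2,\\
&u(0,x,y)=u_0(x,y),
\end{aligned}\right.
\end{equation}
where $\T=\R/2\pi\Z$ and $u_0$ is real with zero mean in $x$. Solutions independent of $y$ solve the KdV equation.

Bourgain \cite{B} proved that \eqref{model} is globally well-posed in $L^2$, and Herr, Schippa and Tzvetkov \cite{HST} obtained local well-posedness slightly below $L^2$. Exponential integrators \cite{KR}, splitting methods \cite{EO} and space-time finite elements \cite{FE} are available for smooth solutions. We know of no convergence theorem for a time discretization of \eqref{model} with $L^2$ data.

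Much more has been done for KdV. Say that a scheme with step $\tau$ has \emph{order $p$ with loss $r$} if
\[
\|u(t_n)-u^n\|_{H^\gamma}\lesssim\tau^p\qquad\text{for }u_0\in H^{\gamma+r}.
\]
The low-regularity integrator of Hofmanov\'a and Schratz \cite{HS} has order $1$ with loss $2$, and its second order version has loss $4$ \cite{WZ1}. The embedded integrators of Wu and Zhao \cite{WZ}, which are our starting point, have order $1$ with loss $1$ for $\gamma>\frac12$, and order $2$ with loss $3$ for $\gamma\geq0$. For $H^s$ data and errors in $L^2$, Rousset and Schratz \cite{RS} obtained order $s/3$ for $0<s\le3$, and Li and Wu \cite{LW} essentially order $s$ for $0<s\le1$. Cao, Li, Wu and Yao \cite{CLWY} reached any order below $\frac{1+2s}{4-4s}$ in $H^{-1/2}$ for $-\frac12<s\le0$. Schemes of general order are constructed in \cite{BrS}. In all these results a positive order is paid for with a positive loss. Explicit solution formulas avoid time stepping altogether for some nonlocal equations in one dimension \cite{ACD,AL}, but they do not apply to \eqref{model}. It is natural to ask whether any loss is necessary when a step may cost only about as much as an FFT.

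The obstacle is computational. The Duhamel expansion converges in $L^2$, so its truncations have high order and no loss. But its terms are multilinear Fourier multipliers with oscillatory, non-separable symbols. In \cite{WZ} the cubic term of KdV is split by a symmetrization into a part that can be computed in physical space and a part in which the phase is frozen, at the price of one derivative. For KP-II the difficulty appears already in the quadratic term, whose symbol contains
\[
\frac{1-\fe^{-i\tau\Omega}}{\Omega},\qquad
\Omega=3\xi\xi_1\xi_2+\frac{3(\xi_1\eta_2-\xi_2\eta_1)^2}{\xi\xi_1\xi_2},\qquad \xi=\xi_1+\xi_2 .
\]
Direct summation of the term of degree $m$ on a grid with $N$ modes per direction takes about $N^{2m}$ operations.

Our scheme never integrates such a phase. The Lax operator provides vector fields $Y_c$ that commute with the KP-II field $X$ and with each other, and whose linear frequencies $c$ can be prescribed mode by mode. We expand the frequencies of $\tau X/2\pi$ in base two, and let $Y_\nu$ be the field whose frequencies are the $\nu$-th digits. Then
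\[
\exp(\tau X)=\exp(X^\flat)\circ\prod_{\nu}\big(\exp(2\pi Y_\nu)\big)^{2^\nu},
\]
where $X^\flat$ and the $Y_\nu$ have bounded frequencies. The linear part of $\exp(2\pi Y_\nu)$ is the identity. Hence, up to any fixed degree in $u$, its iterates are polynomial in the number of iterations, and a few of them determine all the others. It remains to evaluate $Y_\nu$ quickly. This is possible because its symbols are built from the reciprocal of the heat symbol, which can be separated on a hierarchy of sheared rectangles.

The resulting schemes have \textbf{arbitrary order} with \textbf{no loss of derivatives} (\textbf{Theorem \ref{thm:conv}}), at \textbf{quasi-linear cost} per step (\textbf{Theorem \ref{thm:cost}}).

Several ingredients come from earlier work. The formal Bloch solutions and their integrals belong to Krichever's theory \cite{Kr}. Commuting flows were used to study rough KdV solutions by Killip and Vi\c san \cite{KV}. Extrapolation of a near-identity map over many periods is the idea of multi-revolution methods \cite{CMMV}. The fast summation is in the spirit of \cite{GR,DY}, and fast nonlinear Fourier transforms in one dimension go back to \cite{WP}. The bounds on the Duhamel terms are a quantitative form of those of \cite{B}.

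Section \ref{sec:scheme} derives the schemes and states the results. The error estimate is proved in Section \ref{sec:conv} and the operation count in Section \ref{sec:cost}. Section \ref{sec:end} concludes.

\section{Commuting-flow integrators: schemes and derivation}\label{sec:scheme}

\subsection{Notation and basic facts}
Frequencies are written $k=(\xi,\eta)$, and $\Z^2_*=\{k\in\Z^2:\xi\ne0\}$. The mean of $f$ over $\T^2$ is $\langle f\rangle$. The space $H^\gamma$ consists of the complex functions with spectrum in $\Z^2_*$ for which
\[
\|f\|_{H^\gamma}^2=\sum_k(1+|k|)^{2\gamma}|\widehat f(k)|^2<\infty,
\]
and $\|f\|=\|f\|_{H^0}$. A \emph{resolution} is a pair of integers $N=(N_1,N_2)$ with $N_1\ge1$ and $0\le N_2\le N_1$. We put
\[
B_N=\{|\xi|\le N_1,\ |\eta|\le N_2\},\qquad \sharp N=N_1(N_2+1).
\]
Let $\cP_N$ be the subspace of $H^0$ with spectrum in $B_N$, let $\Pi_N$ be the orthogonal projection onto it, and let $\cP=\bigcup_N\cP_N$. The choice $N_2=0$ corresponds to KdV.

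With $\omega(k)=\xi^3-3\eta^2/\xi$, equation \eqref{model} reads
\[
\partial_tu=X(u):=i\omega(D)u+3\partial_x(u^2).
\]
Its flow on real data is denoted by $S(t)$. For $k=k_1+k_2$ with $k,k_1,k_2\in\Z_*^2$ we have
\begin{equation}\label{res}
\Omega:=\omega(k)-\omega(k_1)-\omega(k_2)=3\xi\xi_1\xi_2\Big(1+\frac{\zeta^2}{(\xi_1\xi_2)^2}\Big),\qquad \zeta=\eta_1-\frac{\xi_1\eta}{\xi}.
\end{equation}
The terms of the Duhamel expansion are $U_1(t)f=\fe^{it\omega(D)}f$ and
\begin{equation}\label{picard}
U_j(t)f=3\int_0^t\fe^{i(t-s)\omega(D)}\partial_x\sum_{l=1}^{j-1}U_l(s)f\cdot U_{j-l}(s)f\,ds,\qquad j\ge2.
\end{equation}

A \emph{formal field} is a series $V=\sum_{l\ge1}V_l$, where $V_l:\cP\to\cP$ is a homogeneous polynomial of degree $l$ that commutes with translations. Thus $V_l$ maps $\cP_N$ to $\cP_{lN}$, and $V_1=iv(D)$ for a symbol $v$, which we call the \emph{frequency} of $V$. We also write $V_l$ for the associated symmetric $l$-linear map. Identities between series are understood degree by degree, so no question of convergence arises in this section.

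Fix $m$ and $N$. A \emph{jet} is a tuple $w=(w_1,\dots,w_m)$ with $w_j\in\cP_{jN}$. Substituting $\sum_jz^jw_j$ into $\partial_su=V(u)$, modulo $z^{m+1}$, gives the finite-dimensional triangular system
\begin{equation}\label{jet}
\partial_sw_j=iv(D)w_j+\sum_{l=2}^{j}\ \sum_{j_1+\dots+j_l=j}V_l(w_{j_1},\dots,w_{j_l}),\qquad1\le j\le m.
\end{equation}
Its flow $\exp(sV)$ is entire in $s$ and polynomial in $w$. The substitution respects Lie brackets, so $\exp(V+W)=\exp V\circ\exp W$ whenever $[V,W]=0$. By \eqref{picard},
\begin{equation}\label{jetpicard}
\exp(tX)(f,0,\dots,0)=\big(U_1(t)f,\dots,U_m(t)f\big),\qquad f\in\cP_N.
\end{equation}

\subsection{Commuting fields}
Equation \eqref{model} has the Lax pair \cite{Dr}
\begin{equation}\label{lax}
\mathcal L=\partial_y-\partial_x^2+u,\quad
\mathcal A=-4\partial_x^3+6u\partial_x+3u_x+3(\partial_x^{-1}u_y),\quad
[\mathcal A,\mathcal L]=X(u).
\end{equation}
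For an indeterminate $\kappa$, let $\mathcal L_\kappa=\partial_y-(\partial_x+i\kappa)^2-\kappa^2+u$. Its free part has the symbol
\[
P(k,\kappa)=\xi^2+2\kappa\xi+i\eta .
\]
Let $G$ be the multiplier with symbol $1/P(k,\kappa)$ for $k\ne0$ and symbol $0$ at $k=0$. The equation $\mathcal L_\kappa\psi=\lambda\psi$ has the formal solution $\psi=\sum_{j\ge0}\psi_j$, $\lambda=\sum_{j\ge1}\lambda_j$ given by $\psi_0=1$ and
\begin{equation}\label{RS}
\lambda_j=\langle u\psi_{j-1}\rangle,\qquad
\psi_j=G\Big(\sum_{l=1}^{j-1}\lambda_l\psi_{j-l}-u\psi_{j-1}\Big).
\end{equation}
For $u\in\cP$, each $\lambda_j$ is a rational function of $\kappa$, and each $\psi_j$ is a trigonometric polynomial with such functions as coefficients. For $k\in\Z_*^2$,
\[
P(k,\kappa)=2\xi(\kappa-\kappa_k),\qquad \kappa_k=-\frac\xi2-\frac{i\eta}{2\xi},
\]
and the points $\kappa_k$ are distinct. Given a real, odd, finitely supported function $c$ on $\Z_*^2$, define
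\begin{equation}\label{Hc}
H_c=-2\sum_{\xi>0}c(k)\Res_{\kappa=\kappa_k}\lambda,\qquad Y_c=\partial_x\nabla H_c .
\end{equation}
The gradient refers to the bilinear pairing $\langle fg\rangle$.

\begin{lemma}\label{lem:comm}
The formal field $Y_c$ has frequency $c$, and $[X,Y_c]=[Y_c,Y_{c'}]=0$ for all $c,c'$.
\end{lemma}

\begin{proof}
We have $\lambda_1=0$ and $\lambda_2=-\sum_k\widehat u(k)\widehat u(-k)/P(k,\kappa)$. So $H_c$ begins with $\sum_{\xi>0}c(k)\widehat u(k)\widehat u(-k)/\xi$, and $Y_c$ has frequency $c$.

Let $\phi=1+\cdots$ be the formal eigenfunction of the transposed operator $-\partial_y-(\partial_x-i\kappa)^2-\kappa^2+u$, constructed as in \eqref{RS}. The series $\langle\psi\phi\rangle=1+\cdots$ is invertible, so the two eigenvalues agree. Differentiating $\mathcal L_\kappa\psi=\lambda\psi$ in $u$ and pairing with $\phi$ gives
\[
\nabla\lambda=\psi\phi/\langle\psi\phi\rangle .
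\]
Replace $\partial_x$ by $\partial_x+i\kappa$ in \eqref{lax}. Then $\langle\phi X(u)\psi\rangle=\langle\phi[\mathcal A_\kappa,\mathcal L_\kappa]\psi\rangle=0$. Hence $\langle\nabla H_c\cdot X\rangle=0$.

Next let primes refer to a second indeterminate $\kappa'$. Put $\alpha=i(\kappa-\kappa')$ and $\beta=\kappa'^2+\lambda'-\kappa^2-\lambda$, and
\[
J=\phi'\psi_x-\psi\phi'_x+i(\kappa+\kappa')\psi\phi',\qquad
J'=\phi\psi'_x-\psi'\phi_x+i(\kappa+\kappa')\psi'\phi .
\]
The eigenvalue equations give
\[
(\partial_y+\beta)(\psi\phi')=(\partial_x+\alpha)J,\qquad
(\partial_y-\beta)(\psi'\phi)=(\partial_x-\alpha)J'.
\]
The operators $\partial_x\pm\alpha$ are invertible on trigonometric polynomials over $\C(\kappa,\kappa')$. The transpose of $(\partial_y+\beta)(\partial_x+\alpha)^{-1}$ is $(\partial_y-\beta)(\partial_x-\alpha)^{-1}$. Therefore
\[
0=\langle J\psi'\phi-J'\psi\phi'\rangle
=\big\langle\psi'\phi'(\psi\phi)_x-\psi\phi(\psi'\phi')_x\big\rangle
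=-2\big\langle\psi\phi\,\partial_x(\psi'\phi')\big\rangle .
\]
Dividing by $\langle\psi\phi\rangle\langle\psi'\phi'\rangle$ and taking residues in both variables, we get $\langle\nabla H_c\cdot\partial_x\nabla H_{c'}\rangle=0$.

Finally, $X=\partial_x\nabla H$ with $H=\langle\frac12u_x^2-\frac32(\partial_x^{-1}u_y)^2+u^3\rangle$. For any formal functions $F_1,F_2$, the symmetry of the Hessians gives
\[
\partial_x\nabla\langle\nabla F_1\cdot\partial_x\nabla F_2\rangle
=d(\partial_x\nabla F_1)[\partial_x\nabla F_2]-d(\partial_x\nabla F_2)[\partial_x\nabla F_1].
\]
So the fields commute.
\end{proof}

\subsection{Removal of the oscillation}
Let $t\in\R$. For $k\in B_{mN}\cap\Z_*^2$, the binary expansion of $|t\omega(k)|/2\pi$ gives odd functions $c_\nu$ and $c^\flat$ with
\[
\frac{t\omega(k)}{2\pi}=c^\flat(k)+\sum_{\nu=0}^{\nu_*}2^\nu c_\nu(k),\qquad
|c^\flat(k)|<1,\quad c_\nu(k)\in\{0,\pm1\}.
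\]
Here $\nu_*=O(\log(2N_1(1+|t|)))$. Extend $c_\nu$ by zero and put
\[
\Phi_\nu=\exp(2\pi Y_{c_\nu}),\qquad X^\flat=tX-2\pi\sum_{\nu=0}^{\nu_*}2^\nu Y_{c_\nu}.
\]
On $B_{mN}$, the frequencies of $2\pi Y_{c_\nu}$ and $X^\flat$ are bounded by $2\pi$.

\begin{lemma}\label{lem:factor}
On the space of jets,
\begin{equation}\label{factor}
\exp(tX)=\exp(X^\flat)\circ\Phi_0\circ\Phi_1^{2}\circ\dots\circ\Phi_{\nu_*}^{2^{\nu_*}} .
\end{equation}
For every integer $K\ge0$,
\begin{equation}\label{extrap}
\Phi_\nu^Kw=\sum_{j=0}^{m-1}\Big(\prod_{0\le l<m,\ l\ne j}\frac{K-l}{j-l}\Big)\Phi_\nu^jw .
\end{equation}
\end{lemma}

\begin{proof}
The first identity follows from Lemma \ref{lem:comm}. Since $\fe^{2\pi ic_\nu(D)}$ is the identity, \eqref{jet} shows that $(\Phi_\nu w)_j-w_j$ is a sum of multilinear terms in $w_{j_1},\dots,w_{j_l}$, with $l\ge2$ and $j_1+\dots+j_l=j$. Suppose that $(\Phi_\nu^Kw)_{j'}$ is a polynomial in $K$ of degree at most $j'-1$ for all $j'<j$. Then $(\Phi_\nu^{K+1}w)_j-(\Phi_\nu^Kw)_j$ has degree at most $j-2$, so $(\Phi_\nu^Kw)_j$ has degree at most $j-1$. Thus \eqref{extrap} is Lagrange's interpolation formula.
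\end{proof}

\subsection{The scheme of order $p$}
Formulas \eqref{jetpicard}, \eqref{factor} and \eqref{extrap} express $U_1(t)f,\dots,U_m(t)f$ through logarithmically many flows with bounded frequencies. We replace each flow by a Taylor polynomial in $s$, and evaluate the fields by the FFT algorithm of Section \ref{sec:cost}. That section fixes the parameters in terms of a tolerance $\eps$. Denote the computed terms by $U^\eps_j(t)f\in\cP_{jN}$. They satisfy
\begin{equation}\label{tol}
\|U_j^\eps(t)f-U_j(t)f\|\le\eps\|f\|^j,\qquad1\le j\le m.
\end{equation}

Let $p\ge2$ be an integer, $N$ a resolution, $0<\tau\le1/3$ and $t_n=n\tau$. Let $\dig(n)$ be the number of ones in the binary expansion of $n$. Set
\[
m=12(p+1),\qquad \ell=\lceil\log^2(N_1/\tau)\rceil,\qquad \eps=\fe^{-\ell},\qquad M_n=(1+\dig(n))\,\ell N .
\]
The \emph{commuting-flow integrator of order $p$} is
\begin{equation}\label{scheme}
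u^0=\Pi_Nu_0,\qquad u^{n+1}=\Pi_{M_{n+1}}\Psi(u^n),\qquad
\Psi(w)=\operatorname{Re}\sum_{j=1}^mU_j^\eps(\tau)w ,
\end{equation}
where $\Psi(u^n)$ is computed at resolution $M_n$. The working resolution $M_n$ exceeds $N$ only by logarithmic factors. Its dependence on $n$ will let us control the accumulated projection errors without relating $\tau$ to $N$.

\subsection{Main convergence and complexity results}

\begin{theorem}\label{thm:conv}
Let $p\ge2$, $\gamma\ge0$ and $T,R>0$. There are $\tau_0,C>0$, depending only on these four numbers, with the following property. For every real $u_0$ with $\|u_0\|_{H^\gamma}\le R$, every resolution $N$ and every $0<\tau\le\tau_0$, the scheme \eqref{scheme} satisfies
\begin{equation}\label{main}
\|u(t_n)-u^n\|_{H^\gamma}\le C\big(\tau^p+\|u_0-\Pi_Nu_0\|_{H^\gamma}\big),\qquad0\le t_n\le T.
\end{equation}
\end{theorem}

By an operation we mean an exact arithmetic operation, a comparison or an evaluation of an elementary function.

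\begin{theorem}\label{thm:cost}
For every $m$ there is $C_m$ such that, for all $N$, $t\in\R$, $0<\eps<\frac12$ and $f\in\cP_N$, approximations satisfying \eqref{tol} are computed from the Fourier coefficients of $f$ in at most
\[
C_m\,\sharp N\,\log^{C_m}\!\big(N_1(1+|t|)/\eps\big)
\]
operations, precomputation included. In particular, for $t_n\le T$ a step of \eqref{scheme} takes at most $C\,\sharp N\log^C(N_1/\tau)$ operations, with $C=C(p,T)$.
\end{theorem}

Taking $p>1/\delta$ and $\tau\sim\eps^{1/p}$ gives the total cost of reaching an accuracy $\eps$.

\begin{corollary}\label{cor}
Let $\gamma\ge0$ and $\delta,T>0$. The solution at time $T$ can be computed to accuracy $\eps$ in $H^\gamma$
\begin{itemize}
\item[(i)] in $O(\sharp N(N_1/\eps)^\delta)$ operations, if $u_0\in\cP_N$ lies in a fixed ball of $H^\gamma$;
\item[(ii)] in $O(\eps^{-d/(s-\gamma)-\delta})$ operations, if $u_0$ lies in a fixed ball of $H^s$ with $s>\gamma$. Here $d=2$ for KP-II and $d=1$ for KdV.
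\end{itemize}
\end{corollary}

In (i) with $\gamma=0$, no decay of the Fourier coefficients within $B_N$ is assumed. The $L^2$ mass may sit at the highest frequencies, and still an accuracy $N_1^{-A}$, for any fixed $A$, costs little more than reading the data.

\begin{remark}
The exponent in (ii) is optimal up to $\delta$ among deterministic algorithms that read Fourier coefficients of $u_0$. Let $d=2$. An algorithm that reads fewer than $N_1^2$ coefficients of the zero datum cannot distinguish it from some multiple of $\cos(\xi x+\eta y)$ of size $\sim N_1^{-s}$, with $|k|\sim N_1$. By Lemma \ref{lem:flow} and the symmetry $(t,x)\mapsto(-t,-x)$, the two solutions differ by $\gtrsim N_1^{\gamma-s}$ in $H^\gamma$. The case $d=1$ is the same.
\end{remark}

\begin{remark}
The constants and the power of the logarithm grow quickly with $p$, and we have not tried to reduce them. The results are asymptotic, and we report no numerical experiments. We do not treat $\gamma<0$, so the KdV data below $L^2$ in \cite{CLWY} are not covered.
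\end{remark}

\section{The convergence analysis}\label{sec:conv}

This section uses only the property \eqref{tol} of the computed terms.

\subsection{Tool lemmas}
We need Bourgain's bilinear estimate \cite{B} with an explicit power of the time, and we include a proof. The weight $\rho$ below comes from \cite{B}, and the norm $\ell^2_kL^1_\sigma$ is used as in \cite{CKSTT}.

For functions $f_i(k,\sigma)\ge0$ on $\Z_*^2\times\R$, let $I(f_1,f_2,f_3)$ be the integral of $f_1f_2f_3$ over
\[
k_1+k_2+k_3=0,\qquad \sigma_1+\sigma_2+\sigma_3=\Omega=-\omega(k_1)-\omega(k_2)-\omega(k_3).
\]
This form is symmetric. For dyadic numbers $K_i\sim|\xi_i|$, write $K$ for the largest and $K_{\min}$ for the smallest. The two largest are comparable.

\begin{lemma}\label{lem:count}
Let $f_i$ be supported in $|\xi_i|\sim K_i$, $|\sigma_i|\lesssim L_i$, where $L_i\ge1$. If $\{j,a,b\}=\{1,2,3\}$ and $L_a\le L_b$, then
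\[
I(f_1,f_2,f_3)\lesssim L_a^{1/2}\Big(K_{\min}+(K_aK_b/K_j)^{1/2}L_b^{5/6}\Big)^{1/2}\prod_i\|f_i\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $(j,a,b)=(3,1,2)$ and $k=-k_3$. We may assume that, for fixed $k$, the variable $\xi_1$ takes $O(K_{\min})$ values. This is automatic unless $K_3=K_{\min}$. In that case we cut the supports of $f_1,f_2$ into $\xi$-intervals of length $K_3$. Each interval interacts with $O(1)$ others, so the estimates can be summed by Cauchy--Schwarz.

By Cauchy--Schwarz again, it suffices to show that, for fixed $k$ and $\sigma_3$, the number of $k_1$ with $|\Omega-\sigma_3|\lesssim L_2$ is
\[
\lesssim K_{\min}+(K_1K_2/K_3)^{1/2}L_2^{5/6}.
\]
Fix $\xi_1$ and put $\Delta=\sigma_3/3-\xi\xi_1\xi_2$. By \eqref{res}, $\zeta^2\xi/(\xi_1\xi_2)=\Delta+O(L_2)$. So $\eta_1$ lies in at most two intervals, of length
\[
\lesssim\Big(\frac{K_1K_2}{K_3}\Big)^{1/2}\frac{L_2}{(L_2+|\Delta|)^{1/2}}
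\le\Big(\frac{K_1K_2}{K_3}\Big)^{1/2}\frac{L_2^{5/6}}{(1+|\Delta|)^{1/3}} .
\]
Now $\Delta$ is quadratic in $\xi_1$ with leading coefficient $\xi$. Thus $|\Delta|\ge|\xi|d^2$, where $d$ is the distance from $\xi_1$ to the real parts of the two roots. The sum of $(1+|\Delta|)^{-1/3}$ over $O(K_{\min})$ integers is therefore $\lesssim1+K_3^{-1/3}K_{\min}^{1/3}\lesssim1$.
\end{proof}

Fix $\Lambda_0\ge1$. Put $\Lambda=\Lambda_0+|\sigma|$ and $\rho=\max(1,\Lambda/|\xi|^3)^{1/4}$, and define
\[
\|f\|_{\mathcal X^{\pm}}=\|\Lambda^{1/2}\rho^{\pm1}f\|_{L^2},\qquad
\|f\|_{\mathcal E}=\|\Lambda f\|_{\ell^2_kL^\infty_\sigma},\qquad
\mathcal Z^\pm=\mathcal X^\pm+\mathcal E .
\]

\begin{lemma}\label{lem:tri}
Uniformly in $\Lambda_0\geq1$,
\[
I(f_1,f_2,|\xi|f_3)\lesssim\Lambda_0^{-1/12}\|f_1\|_{\mathcal Z^+}\|f_2\|_{\mathcal Z^+}\|f_3\|_{\mathcal Z^-}.
\]
\end{lemma}

\begin{proof}
We may assume that each $f_i$ lies in the unit ball of one of the two summands of its space. Put $g_1=f_1$, $g_2=f_2$ and $g_3=f_3/\rho$. Each $g_i$ satisfies $\|\Lambda^{1/2}g_i\|_{L^2}\le1$ or $\|g_i\|_{\mathcal E}\le1$.

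Restrict the integral to the region where $\Lambda_j$ is the largest of the $\Lambda_i$, and let $a,b$ be the other indices. By \eqref{res}, $\Lambda_j\gtrsim|\Omega|\ge3|\xi_1\xi_2\xi_3|$. Thus $\Theta:=|\xi_1\xi_2\xi_3|/\Lambda_j\lesssim1$, and the definition of $\rho$ gives
\begin{equation}\label{rho}
|\xi_3|\rho_3\lesssim K\Theta^{-1/4}(K_3/K)^{1/2},\qquad \rho_j\gtrsim(K/K_j)^{1/2}.
\end{equation}

\emph{Case 1: $f_j\in\mathcal X^\pm$.} Decompose into blocks $|\xi_i|\sim K_i$, $\Lambda_i\sim L_i$, where $L_i\in\Lambda_02^{\mathbb N_0}$. Let $\beta(K_j,L_j)$ be the $\mathcal X^\pm$ norm of the block of $f_j$. For $i=a,b$, let $\alpha_i(K_i)$ be the supremum over $L_i$ of $L_i^{1/2}$ times the $L^2$ norm of the block of $g_i$. Then $\sum\beta^2\le1$, and $\sum\alpha_i^2\lesssim1$ for both types of $g_i$.

Use the first bound in \eqref{rho}, and also the second if $j\ne3$. On a block, the factor $|\xi_3|\rho_3$ times the $L^2$ norm of $g_j$ is then
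\[
\lesssim K\Theta^{-1/4}(K_j/K)^{1/2}L_j^{-1/2}\beta .
\]
Moreover,
\[
L_j^{-1/2}\sim\Theta^{1/2}K^{-1}K_{\min}^{-1/2},\qquad
(K_aK_b/K_j)^{1/4}\sim(K/K_j)^{1/2}K_{\min}^{1/4}.
\]
So Lemma \ref{lem:count} bounds the contribution of the block by
\[
\max(L_a,L_b)^{-1/12}\,\Theta^{1/4}\Big[(K_j/K)^{1/2}+K_{\min}^{-1/4}\Big]\,\beta\alpha_a\alpha_b .
\]
The sum over $L_a,L_b$ gives the factor $\Lambda_0^{-1/12}$.

If $K_j=K_{\min}$, use $\beta\le1$. The factor $\Theta^{1/4}$ is summable in $L_j$, the bracket is summable in $K_j\le K$, and $\sum_{K_a\sim K_b}\alpha_a\alpha_b\lesssim1$. Otherwise we have, say, $K_a=K_{\min}$ and $K_j\sim K_b\sim K$. The bracket is bounded, and $\Theta\sim K^2K_a/L_j\lesssim1$. Schur's test in $(K_a,L_j)$ bounds the sum over these two variables by $C\alpha_b(\sum_{L_j}\beta^2)^{1/2}$. Cauchy--Schwarz in $K$ finishes this case.

\emph{Case 2: $f_j\in\mathcal E$.} Now $g_j\le h_j(k_j)/\Lambda_j$ with $\|h_j\|_{\ell^2}\le1$. By \eqref{rho},
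\[
\frac{|\xi_3|\rho_3}{\Lambda_j}\lesssim W\,(\Lambda_a\Lambda_b)^{-1/12},\qquad
W=K|\xi_1\xi_2\xi_3|^{-1/4}|\Omega|^{-7/12}.
\]
For $i=a,b$, the function $h_i=\int\Lambda^{-1/12}g_i\,d\sigma$ has $\ell^2$ norm $\lesssim\Lambda_0^{-1/12}$. So it suffices to bound the trilinear form with the symmetric kernel $W$ on $\ell^2$. We may restrict to the region where $|\xi_3|$ is the largest. For fixed $k_3$, summation in $\eta_1$ by \eqref{res} gives
\[
\sum_{k_1}W^2\lesssim\sum_{\xi_1}\frac{K^2|\xi_1\xi_2|}{|\xi_1\xi_2\xi_3|^{5/3}}
\lesssim K^{-1/3}\sum_{1\le l\le 2K}l^{-2/3}\lesssim1 .
\]
Cauchy--Schwarz completes the proof.
\end{proof}

\begin{lemma}\label{lem:picard}
For $\gamma\ge0$, $j\ge2$ and $0<t\le1$, the polynomial $U_j(t)$ extends continuously to $H^\gamma$, and
\[
\|U_j(t)f\|_{H^\gamma}\le\big(C_\gamma t^{1/12}\|f\|\big)^{j-1}\|f\|_{H^\gamma}.
\]
\end{lemma}

\begin{proof}
Let $f\in\cP$ and put
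\[
F_j(k,\sigma)=\int_0^\infty\fe^{-(j\Lambda_0+i\sigma+i\omega(k))s}\,\widehat{U_j(s)f}(k)\,ds .
\]
Then $F_1=\widehat f/(\Lambda_0+i\sigma)$, so $\|F_1\|_{\mathcal E}\lesssim\|f\|$. By \eqref{picard},
\[
|F_j|\lesssim\sum_{l=1}^{j-1}\mathcal B(|F_l|,|F_{j-l}|),\qquad \mathcal B(F,F')=\frac{|\xi|}{\Lambda}\,F*F',
\]
where $*$ is convolution in the variables $(k,\sigma+\omega(k))$. Test Lemma \ref{lem:tri} with $f_3\in\mathcal X^-$, and with $f_3=h(k)/\Lambda$ for $h\in\ell^2$. This gives
\[
\|\mathcal B(F,F')\|_{\mathcal X^+}+\|\mathcal B(F,F')\|_{\ell^2_kL^1_\sigma}
\lesssim\Lambda_0^{-1/12}\|F\|_{\mathcal Z^+}\|F'\|_{\mathcal Z^+}.
\]
Iterating, we bound $|F_j|$ by $C^{j-1}$ times a sum over at most $4^j$ binary trees, with $\mathcal B$ at the vertices and $|F_1|$ at the leaves. Since $\mathcal B$ is positive and $(1+|k_1+\dots+k_j|)^\gamma\le j^\gamma\sum_i(1+|k_i|)^\gamma$, the Sobolev weight can be moved to one leaf. Hence
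\[
\|(1+|k|)^\gamma F_j\|_{\ell^2_kL^1_\sigma}\le\big(C_\gamma\Lambda_0^{-1/12}\|f\|\big)^{j-1}\|f\|_{H^\gamma}.
\]
Fourier inversion at time $t$ costs a factor $\fe^{j\Lambda_0t}$, and we choose $\Lambda_0=1/t$. The same argument with different functions at the leaves bounds the associated multilinear map, which gives the continuous extension.
\end{proof}

So $\sum_jU_j(t)f$ converges in $H^\gamma$ for complex $f\in H^\gamma$ and $t\le c_\gamma(1+\|f\|)^{-12}$. For smooth real $f$ the sum is the smooth solution of \eqref{model}. By continuity it equals $S(t)f$ for every real $f\in H^\gamma$.

\subsection{Local error}

\begin{lemma}\label{lem:local}
Let $t_n\le T$, and let $w\in\cP_{M_n}$ be real with $\|w\|_{H^\gamma}\le R$. For $\tau\le\tau_0(\gamma,R)$,
\[
\|\Psi(w)-S(\tau)w\|_{H^\gamma}\le C\tau^{p+1},\qquad C=C(p,\gamma,T,R).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:picard}, the terms with $j>m$ contribute $O(\tau^{m/12})=O(\tau^{p+1})$. By \eqref{tol}, the computed terms add an error $O((N_1/\tau)^C\fe^{-\ell})$. This is $O(\tau^{p+1})$ because $\ell\ge\log^2(N_1/\tau)$.
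\end{proof}

\subsection{Stability}

\begin{lemma}\label{lem:flow}
Given $\gamma,T,R$, there are $\delta,C>0$ with the following property. For $0\le t\le T$, the map $S(t)$ extends holomorphically to the complex $\delta$-neighborhood in $H^\gamma$ of the real ball of radius $R$. On this neighborhood, $S(t)$ and $d^2S(t)$ are bounded by $C$, and $\|dS(t)\|\le1+Ct^{1/12}$.
\end{lemma}

\begin{proof}
The $L^2$ norm of real solutions is conserved. So Lemma \ref{lem:picard} can be iterated with a uniform time step, and real solutions starting in the ball stay in a ball of radius $R'$ up to time $T$. On the complex ball of radius $R'+2$, the Duhamel series is holomorphic and equals $\fe^{it\omega(D)}+O(t^{1/12})$ for $t\le t_*(R',\gamma)$. Cauchy's estimates bound its derivatives on the ball of radius $R'+1$. We compose at most $\lceil T/t_*\rceil$ such maps, and take $\delta$ so small that the images stay in this ball.
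\end{proof}

The next lemma limits the spreading of frequencies. Let $f\in\cP_N$ be real with $\|f\|_{H^\gamma}\le R$, and put $v(t)=S(t)f$.

\begin{lemma}\label{lem:tail}
There are $c,C>0$, depending only on $\gamma,T,R$, with the following property. Let $r\ge\ell$, let $s,t\ge0$ with $s+t\le T$, and let $w\in\cP_{rN}$ be real with $\|w-v(t)\|_{H^\gamma}\le1$. Then
\[
\|(1-\Pi_{(r+\ell)N})S(s)w\|_{H^\gamma}\le C\big(\fe^{-c\ell}+\|w-v(t)\|_{H^\gamma}^2\big).
\]
\end{lemma}

\begin{proof}
Let $T_z$ be the multiplier $\fe^{iz\xi/N_1}$ or $\fe^{iz\eta/N_2}$. If $N_2=0$, nothing depends on $y$ and only the first is needed. For $|\operatorname{Im}z|\le c$, the function $T_zf$ is within $O(c)$ of the real function $T_{\operatorname{Re}z}f$. Take $c$ small. By Lemma \ref{lem:flow}, $S(t)T_zf$ is holomorphic in this strip and stays within $O(c)$ of $T_{\operatorname{Re}z}v(t)$.

For real $z$ and $h\in\cP_{rN}$, translation invariance gives
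\[
T_zv(t)=S(t)T_zf,\qquad T_z\,dS(s)(v(t))h=dS(s)(T_zv(t))\,T_zh .
\]
Both identities extend to the strip, one Fourier coefficient at a time. Take $z=\pm ic$ and use $\|T_zh\|_{H^\gamma}\le\fe^{cr}\|h\|_{H^\gamma}$. We obtain
\[
\|(1-\Pi_{\ell N})v(t)\|_{H^\gamma}\le C\fe^{-c\ell},\qquad
\|(1-\Pi_{(r+\ell)N})\,dS(s)(v(t))h\|_{H^\gamma}\le C\fe^{-c\ell}\|h\|_{H^\gamma}.
\]
Now let $h=\Pi_{rN}(w-v(t))$. Then $w-v(t)=h+O(\fe^{-c\ell})$, and Taylor's formula gives
\[
S(s)w=v(t+s)+dS(s)(v(t))h+O\big(\fe^{-c\ell}+\|w-v(t)\|^2_{H^\gamma}\big).
\]
The claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}}
All norms in this proof are those of $H^\gamma$. Let $v(t)=S(t)\Pi_Nu_0$. By Lemma \ref{lem:flow}, $\|u(t)-v(t)\|\le C\|u_0-\Pi_Nu_0\|$. It remains to show that
\begin{equation}\label{ind}
\|u^n-v(t_n)\|\le A\tau^p
\end{equation}
for a suitable $A$. This is trivial for $n=0$. Assume it for all indices below $n$. Take $\tau_0$ so small that $A\tau^p\le1$ and $A^2\tau^{2p}\le\tau^{p+1}$, which is possible since $p\ge2$. The constants $C$ below do not depend on $A$.

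For $1\le j\le n$, let $2^i$ be the largest power of two dividing $j$. Put
\[
j'=j-2^i,\qquad d_j=u^j-S(2^i\tau)u^{j'} .
\]
Since $\dig(j)=\dig(j')+1$, we have $M_j=M_{j'}+\ell N$. So Lemma \ref{lem:tail} gives
\[
\|(1-\Pi_{M_j})S(2^i\tau)u^{j'}\|\le C\tau^{p+1}.
\]
For $q<i$ we have $(j-2^q)'=j-2^{q+1}$, and the following sum telescopes:
\begin{align*}
\Psi(u^{j-1})-S(2^i\tau)u^{j'}={}&\Psi(u^{j-1})-S(\tau)u^{j-1}\\
&+\sum_{q=0}^{i-1}\Big[S(2^q\tau)u^{j-2^q}-S(2^q\tau)\big(u^{j-2^q}-d_{j-2^q}\big)\Big].
\end{align*}
All arguments of $S$ lie in a fixed real ball. Let $D_i$ be the maximum of $\|d_j\|$ over the odd multiples $j\le n$ of $2^i$. Lemmas \ref{lem:local} and \ref{lem:flow} yield
\[
D_i\le C\tau^{p+1}+\sum_{q<i}\big(1+C(2^q\tau)^{1/12}\big)D_q .
\]
Since $2^i\tau\le T$, it follows that
\[
D_i\le C\tau^{p+1}\prod_{q<i}\big(2+C(2^q\tau)^{1/12}\big)\le C2^i\tau^{p+1}.
\]
Finally, the sequence $n,n',n'',\dots,0$ deletes the binary ones of $n$ one at a time. Telescoping along it and using Lemma \ref{lem:flow}, we get
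\[
\|u^n-S(t_n)u^0\|\le C\big(\|d_n\|+\|d_{n'}\|+\cdots\big)\le Cn\tau^{p+1}\le CT\tau^p .
\]
With $A=CT$ this proves \eqref{ind}. \qed

\section{The complexity analysis}\label{sec:cost}

In this section constants depend only on $m$ and on the fixed exponents of the sums below. Put $\cN=2N_1(1+|t|)$. A quantity is \emph{moderate} if it is $O(\cN^C)$, and \emph{polylogarithmic} if it is $O(\log^C(\cN/\eps))$. A computation is \emph{fast} if its cost is $\sharp N$ times a polylogarithmic factor. It stays fast if $N$ is multiplied by a constant, or if $\eps$ is replaced by any $\eps'$ with $\log(1/\eps')$ polylogarithmic.

\subsection{Chain sums}
For $k=(\xi,\eta)$ with $\xi>0$ and $k'=(\xi',\eta')$, put
\[
P_k(k')=P(k',\kappa_k)=\xi'(\xi'-\xi)+i\Big(\eta'-\frac\eta\xi\,\xi'\Big).
\]
This vanishes at $k'=0$ and $k'=k$. At every other lattice point its real or its imaginary part is a nonzero integer, so $|P_k(k')|\ge1$.

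Fix integers $r\ge1$, $a_i\ge1$, $b_i\ge0$ and $e_0,e_r\in\{0,1\}$. A \emph{chain sum} is
\begin{equation}\label{chain}
\mathcal C(k)=\sum_{k_1,\dots,k_{r-1}\notin\{0,k\}}\ \prod_{i=1}^r\widehat f_i(k_{i-1}-k_i)\prod_{i=1}^{r-1}\frac{\xi_i^{b_i}}{P_k(k_i)^{a_i}},
\qquad k_0=e_0k,\quad k_r=e_rk .
\end{equation}
We call $k_1,\dots,k_{r-1}$ the \emph{nodes} and $\widehat f_1,\dots,\widehat f_r$ the \emph{edges}. The weights of all nodes depend on the output frequency $k$, so \eqref{chain} is not an iterated convolution.

\begin{lemma}\label{lem:chain}
For $f_1,\dots,f_r\in\cP_N$, a fast computation gives $\mathcal C(k)$ for all $k\in B_N$ with $\xi>0$, with error at most $\eps\prod_i\|f_i\|$. The computed values are multilinear in $f_1,\dots,f_r$.
\end{lemma}

\begin{proof}
\emph{Step 1: dyadic decomposition.} Restrict to $\Xi\le\xi<2\Xi$ with $\Xi$ dyadic. Fix cutoffs of Gevrey class two, built from $\fe^{-1/s}$ in the usual way, as follows. The function $\varphi$ is supported in $[\frac14,4]$, and $\sum_{\mu=1,4,16,\dots}\varphi(s/\mu)=1$ for $s\ge1$. The functions $\chi_0,\chi_1$ have sum one and are supported in $(-\infty,\frac23]$ and $[\frac13,\infty)$ respectively.

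At the node $k_i$ insert $\varphi(|P_k(k_i)|/\mu_i)$. We call $\mu_i$ the \emph{level} of the node. If $\mu_i\le\Xi^2$, insert also $\chi_{e_i}(\xi_i/\xi)$ with $e_i\in\{0,1\}$. If $\mu_i>\Xi^2$, put $e_i=0$. In nonzero terms all nodes lie in $B_{(r+1)N}$, so only moderate levels occur. There are thus polylogarithmically many pieces, and we fix one.

Let $W_i(k,k_i)$ be the resulting weight of the node $k_i$. It vanishes near $0$ and $k$, so the sums now run over $\Z^2$. With $h=k_i-e_ik=(h_1,h_2)$,
\begin{equation}\label{Ph}
P_k(k_i)=h_1\big(h_1+(2e_i-1)\xi\big)+i\Big(h_2-\frac\eta\xi h_1\Big).
\end{equation}

\emph{Step 2: tiles.} For a level $\mu$, put
\[
A_\mu=\min(\mu/\Xi,\sqrt\mu),\qquad s_\mu=\mu/A_\mu=\max(\Xi,\sqrt\mu).
\]
If $\mu\ge\Xi^2$, a \emph{tile} of level $\mu$ and slope $q\in s_\mu\Z$ is the set
\[
\{k\in\Z^2:\ \Xi\le\xi<2\Xi,\ \ q\le\eta/\xi<q+s_\mu\}.
\]
If $\mu<\Xi^2$, cut each tile of level $\Xi^2$ by the grid of mesh $\max(1,A_\mu)\times\mu$ in the coordinates $(\xi,\eta-q\xi)$. The pieces are the tiles of level $\mu$, and they inherit the slope $q$. Tiles of a lower level refine those of a higher level. To a tile $Q$ of level $\mu$ and slope $q$ we attach the parallelogram
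\[
R_Q=\{h\in\R^2:\ |h_1|\le A_\mu,\ |h_2-qh_1|\le\mu\}.
\]
For $k\in Q$ the following hold.
\begin{itemize}
\item[(a)] $Q\subset k+2R_Q$ and $|\eta/\xi-q|\le s_\mu$.
\item[(b)] If $\mu_i\le\mu$, then $h\mapsto W_i(k,e_ik+h)$ is supported in $16R_Q$.
\item[(c)] If $\mu_i=\mu$ and $\eps'=(\eps/\cN)^C$, then
\begin{equation}\label{sep}
W_i(k,e_ik+h)=\sum_\theta g_\theta(k)\,\fe^{i\theta\cdot h}+O(\eps'),\qquad h\in64R_Q .
\end{equation}
Here $\theta$ runs over polylogarithmically many vectors in $\R^2$ that depend on $Q$ but not on $k$. The $g_\theta(k)$ are moderate, and are computed at polylogarithmic cost for each $k$.
\end{itemize}

Property (a) is immediate from the definitions. For (b), we have $|P_k(k_i)|\le4\mu_i$ on the support. If $\mu_i\le\Xi^2$, the cutoff $\chi_{e_i}$ ensures $|h_1+(2e_i-1)\xi|\ge\Xi/3$, so $|h_1|\le12\mu_i/\Xi$ by \eqref{Ph}. If $\mu_i>\Xi^2$, then $\xi<2\sqrt{\mu_i}$ and hence $|h_1|\le4\sqrt{\mu_i}$. In both cases $|h_1|\le12A_\mu$, and by (a),
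\[
|h_2-qh_1|\le4\mu+12s_\mu A_\mu=16\mu .
\]

For (c), substitute $h=(A_\mu z_1,\ qA_\mu z_1+\mu z_2)$. We have
\[
A_\mu^2\le\mu,\qquad A_\mu\xi\le2\mu,\qquad |q-\eta/\xi|A_\mu\le\mu .
\]
So $P_k(k_i)/\mu$ is a polynomial in $z$ with bounded coefficients. When $\chi_{e_i}$ is present, its argument is $e_i+(A_\mu/\xi)z_1$ with $A_\mu/\xi\le1$. The factor $\xi_i^{b_i}$ is a polynomial in $z_1$ with moderate coefficients. Hence $W_i$ is a moderate multiple of a function of $z$ that is supported in $[-16,16]^2$ and obeys uniform Gevrey bounds of class two. Its Fourier coefficients on $[-64,64]^2$ decay like $\exp(-c|l|^{1/2})$, $l\in\Z^2$. Trigonometric interpolation of degree $O(\log^2(\cN/\eps))$ gives \eqref{sep}.

\emph{Step 3: elimination of the nodes.} We remove the nodes in order of decreasing level. The edges may come to depend on the current tile, but never on the point $k$ within it.

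Let $k_j$ be a remaining node of highest level, the remaining nodes being numbered consecutively. Pass to the tiles $Q$ of level $\mu_j$ that meet $B_N$, and choose $k_*\in Q\cap B_N$ in each. For $k\in Q$, by (a) and (b), the nonzero terms satisfy
\begin{equation}\label{edge}
k_{i-1}-k_i\in(e_{i-1}-e_i)k_*+34R_Q\qquad\text{for all }i.
\end{equation}
So we may restrict each edge to the set in \eqref{edge} without changing the sum. After this restriction, the conditions $\widehat f_{j+1}(k_j-k_{j+1})\ne0$ and $k_{j+1}-e_{j+1}k\in16R_Q$ force $k_j-e_jk\in52R_Q$. Therefore we may replace $W_j$ by the trigonometric polynomial in \eqref{sep}, even though that polynomial is not compactly supported.

For each $\theta$ we have
\[
\fe^{i\theta\cdot(k_j-e_jk)}=\fe^{i(e_r-e_j)\theta\cdot k}\prod_{i>j}\fe^{i\theta\cdot(k_{i-1}-k_i)} .
\]
Absorb the factors of the product into the edges $\widehat f_i$, $i>j$. The node $k_j$ then carries no weight, and summation over it replaces two edges by their convolution $\widehat f_j*\widehat f_{j+1}$.

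Thus on $Q$ the chain becomes a combination of polylogarithmically many chains with one node fewer. Their edges do not depend on $k\in Q$, and the coefficients are known moderate functions of $k$. After $r-1$ rounds each chain is a single edge, evaluated at $(e_0-e_r)k$.

Every edge that occurs has support in $B_{rN}$. Its $\ell^1$ norm is at most the product of the $\ell^1$ norms of the original edges merged into it. So the total error is $\eps'\prod_i\|f_i\|$ times a moderate and a polylogarithmic factor, and a large exponent in (c) makes it at most $\eps\prod_i\|f_i\|$. The procedure is multilinear.

\emph{Step 4: cost.} On a tile $Q$ of level $\mu$ and slope $q$, each restricted edge is supported in a translate of $34R_Q\cap B_{2rN}$. In the coordinates $(\xi,\eta-q\xi)$ if $\mu\le N_2$, and $(\xi,\eta)$ otherwise, this set lies in a rectangle with $O(n_Q)$ lattice points, where
\[
n_Q=\Big(1+\min\Big(A_\mu,\,N_1,\,\frac{\mu+N_2}{|q|}\Big)\Big)\big(1+\min(\mu,N_2)\big).
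\]
As $q$ is an integer, the convolutions are ordinary two-dimensional FFTs of cost $O(n_Q\log\cN)$. It remains to show that, for each level,
\begin{equation}\label{pack}
\sum_{Q\cap B_N\ne\emptyset}n_Q\lesssim\sharp N\log\cN .
\end{equation}
We have $\Xi\le N_1$, and $O(1+N_2/(\Xi s_\mu))$ slopes occur. There are four cases.

If $\mu\ge\Xi^2$ and $\sqrt\mu\ge N_2$, there are $O(1)$ tiles, each with $n_Q\lesssim\sharp N$.

If $\mu\ge\Xi^2$ and $\sqrt\mu<N_2$, the slopes are $q=l\sqrt\mu$ with $|l|\lesssim N_2/\sqrt\mu$. The tile with $l=0$ contributes $O(\sharp N)$. The others contribute
\[
\lesssim\sum_{1\le l\lesssim N_2/\sqrt\mu}\Big(1+\frac{\mu+N_2}{l\sqrt\mu}\Big)\min(\mu,N_2)
\lesssim N_2^{3/2}+\sqrt\mu\,N_2\log\cN\lesssim\sharp N\log\cN,
\]
since $N_2\le N_1$.

If $\mu<\Xi^2\le N_2$, there are $O(N_2/\Xi^2)$ slopes. Each has $O(\Xi^3/((1+A_\mu)\mu))$ tiles, and $n_Q\lesssim(1+A_\mu)\mu$. The total is $O(\Xi N_2)$.

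If $\mu<\Xi^2$ and $N_2<\Xi^2$, there are $O(1)$ slopes, and $|q|\lesssim\Xi$. For each slope the grid has $O(\Xi/(1+A_\mu))$ columns. On the part of a column inside $B_N$, the coordinate $\eta-q\xi$ varies by $O(N_2+|q|A_\mu)=O(N_2+\mu)$. So $O(1+N_2/\mu)$ tiles of the column meet $B_N$. The total is
\[
\lesssim\Xi\,(1+N_2/\mu)\big(1+\min(\mu,N_2)\big)\lesssim\Xi(1+N_2).
\]
This proves \eqref{pack} and the lemma.
\end{proof}

\subsection{Evaluation of the fields}

\begin{lemma}\label{lem:field}
Let $c$ be supported in $B_N$ with $|c|\le1$, and let $2\le l\le m$. The $l$-linear part $Y_{c,l}$ of $Y_c$ has moderate norm on $\cP_N$. For $f_1,\dots,f_l\in\cP_N$, a fast computation gives $Y_{c,l}(f_1,\dots,f_l)$ with error at most $\eps\prod_i\|f_i\|$.
\end{lemma}

\begin{proof}
By induction in \eqref{RS}, $\lambda_{l+1}$ is a fixed polynomial in the quantities
\[
\langle uG^{a_1}u\cdots G^{a_{r-1}}u\rangle
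=\sum_{k_1,\dots,k_{r-1}\ne0}\ \prod_{i=1}^r\widehat u(k_{i-1}-k_i)\prod_{i=1}^{r-1}P(k_i,\kappa)^{-a_i},\qquad k_0=k_r=0 .
\]
Put $\kappa=\kappa_k+z$, so that $P(k_i,\kappa)=P_k(k_i)+2\xi_iz$. Split the sum according to which nodes equal $k$. Such a node gives the factor $(2\xi z)^{-a_i}$ and cuts the sum into two independent sums. Every other node gives
\[
\sum_{b\ge0}\binom{-a_i}{b}\frac{(2\xi_i)^b}{P_k(k_i)^{a_i+b}}\,z^b .
\]
The order of the pole at $z=0$ is bounded in terms of $l$. So $\Res_{\kappa=\kappa_k}\lambda_{l+1}$ is a fixed finite linear combination of products of chain sums and powers of $1/\xi$.

Let $H_{c,l+1}(f_0,\dots,f_l)$ be the symmetric $(l+1)$-linear form of $H_c$ on $\cP_{lN}$. It is obtained by distributing $f_0,\dots,f_l$ over the edges and averaging. Its norm is moderate because $|P_k|\ge1$ in \eqref{chain}. By Lemma \ref{lem:chain}, a fast arithmetic circuit computes a multilinear form that differs from it by at most $\eps/\cN^C$ in norm.

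The Baur--Strassen theorem \cite{BS} states that all first partial derivatives of the output of an arithmetic circuit can be computed with a constant multiple of its number of operations. Apply it to the Fourier coefficients of $f_0$. Since
\[
\big\langle f_0\,\partial_x^{-1}Y_{c,l}(f_1,\dots,f_l)\big\rangle=(l+1)H_{c,l+1}(f_0,\dots,f_l),
\]
we obtain $Y_{c,l}(f_1,\dots,f_l)$. The error bound follows by duality.
\end{proof}

\subsection{Evaluation of the flows}

\begin{lemma}\label{lem:taylor}
Let $V$ be $X^\flat$ or one of the fields $2\pi Y_{c_\nu}$. On jets of moderate size, $\exp V$ has a moderate Lipschitz constant, and a fast computation gives $\exp(V)w$ with error at most $\eps$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:field} at resolution $mN$, the maps $V_l$ with $2\le l\le m$ have moderate norms and can be evaluated fast. For $X^\flat$ we use here that $\nu_*=O(\log\cN)$. The linear part is applied directly as a multiplier, and $|v|\le2\pi$ on $B_{mN}$.

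Variation of constants in \eqref{jet} and induction on $j$ show that $\exp(sV)w$ is moderate for all complex $s$ with $|s|\le2$ and all complex jets of moderate size. Cauchy's estimate in $w$ gives the Lipschitz bound. Cauchy's estimate in $s$ shows that the Taylor coefficient $w^{(n)}$ of $s^n$ is $O(2^{-n}\cN^C)$. So the Taylor polynomial of degree $n_*=O(\log(\cN/\eps))$ has error at most $\eps/2$ at $s=1$.

The coefficients are given by $w^{(0)}=w$ and
\[
(n+1)w_j^{(n+1)}=iv(D)w_j^{(n)}+\sum_{l=2}^j\ \sum_{\substack{j_1+\dots+j_l=j\\ n_1+\dots+n_l=n}}V_l\big(w_{j_1}^{(n_1)},\dots,w_{j_l}^{(n_l)}\big).
\]
This takes $O(n_*^m)$ evaluations of the $V_l$. As long as the errors are at most one, each step of the recursion amplifies them by at most $(\cN n_*)^C$. It therefore suffices to evaluate the $V_l$ with tolerance $\eps(\cN n_*)^{-C'n_*}$. The logarithm of its reciprocal is polylogarithmic.
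\end{proof}

\subsection{Proof of Theorem \ref{thm:cost}}
By homogeneity we may assume $\|f\|=1$. Apply \eqref{factor} to the jet $(f,0,\dots,0)$, computing each power by \eqref{extrap}. This takes $O(\log\cN)$ evaluations of the flows in Lemma \ref{lem:taylor}, and $O(\log\cN)$ linear combinations with moderate coefficients.

All exact intermediate jets are moderate. Indeed, by Lemma \ref{lem:comm} each of them has the form $\exp(V)(f,0,\dots,0)$, where $V$ is a real linear combination of $X$ and the $Y_{c_\nu}$ with moderate coefficients. The frequency of $V$ is real and its nonlinear terms have moderate norms, so the claim follows from \eqref{jet} by induction on $j$.

Each stage therefore amplifies errors of size at most one by a moderate factor, and the total amplification is at most $\exp(C\log^2\cN)$. We use Lemma \ref{lem:taylor} with tolerance $\eps\exp(-C'\log^2\cN)$. The computation is fast, and by \eqref{jetpicard} its output satisfies \eqref{tol}.

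For the scheme \eqref{scheme}, we have $1+\dig(n)\le C\log(1/\tau)$ when $t_n\le T$, and $\log(1/\eps)=\ell$. Hence $\sharp M_n\le C\,\sharp N\log^6(N_1/\tau)$, and the bound on the cost of a step follows. \qed

\section{Conclusion}\label{sec:end}

The periodic KP-II and KdV equations admit explicit integrators of every order that lose no derivatives in $H^\gamma$, $\gamma\ge0$, need no CFL condition, and have quasi-linear cost per step. So for these equations rough data limit the spatial accuracy but not the order in time. Integrability enters only through algebraic identities between formal series, which is why the data may be large. Practical implementations with small constants, and the extension to other integrable equations in two dimensions, remain open.

\begin{thebibliography}{99}

\bibitem{ACD} Y. Alama Bronsard, X. Chen, M. Dolbeault, Spectrally accurate fully discrete schemes for some nonlocal and nonlinear integrable PDEs via explicit formulas, arXiv:2412.13480.

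\bibitem{AL} Y. Alama Bronsard, T. Laurens, On the convergence of explicit formulas for $L^2$ solutions to the Benjamin--Ono and continuum Calogero--Moser equations, arXiv:2602.19046.

\bibitem{BS} W. Baur, V. Strassen, The complexity of partial derivatives, Theoret. Comput. Sci. 22 (1983), 317--330.

\bibitem{B} J. Bourgain, On the Cauchy problem for the Kadomtsev--Petviashvili equation, Geom. Funct. Anal. 3 (1993), 315--341.

\bibitem{BrS} Y. Bruned, K. Schratz, Resonance-based schemes for dispersive equations via decorated trees, Forum Math. Pi 10 (2022).

\bibitem{CLWY} J. Cao, B. Li, Y. Wu, F. Yao, Computing rough solutions of the KdV equation below $L^2$, arXiv:2506.21969.

\bibitem{CMMV} P. Chartier, J. Makazaga, A. Murua, G. Vilmart, Multi-revolution composition methods for highly oscillatory differential equations, Numer. Math. 128 (2014), 167--192.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$, J. Amer. Math. Soc. 16 (2003), 705--749.

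\bibitem{DY} L. Demanet, L. Ying, Discrete symbol calculus, SIAM Rev. 53 (2011), 71--104.

\bibitem{Dr} V. S. Dryuma, Analytic solution of the two-dimensional Korteweg--de Vries equation, JETP Lett. 19 (1974), 387--388.

\bibitem{EO} L. Einkemmer, A. Ostermann, A splitting approach for the Kadomtsev--Petviashvili equation, J. Comput. Phys. 299 (2015), 716--730.

\bibitem{GR} L. Greengard, V. Rokhlin, A fast algorithm for particle simulations, J. Comput. Phys. 73 (1987), 325--348.

\bibitem{FE} Hamiltonian space-time finite element discretisations of the Kadomtsev--Petviashvili equation, preprint, arXiv:2612.29700.

\bibitem{HST} S. Herr, R. Schippa, N. Tzvetkov, The Cauchy problem for the periodic Kadomtsev--Petviashvili--II equation below $L^2$, arXiv:2407.12222.

\bibitem{HS} M. Hofmanov\'a, K. Schratz, An exponential-type integrator for the KdV equation, Numer. Math. 136 (2017), 1117--1137.

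\bibitem{KV} R. Killip, M. Vi\c san, KdV is well-posed in $H^{-1}$, Ann. of Math. 190 (2019), 249--305.

\bibitem{KR} C. Klein, K. Roidot, Fourth order time-stepping for Kadomtsev--Petviashvili and Davey--Stewartson equations, SIAM J. Sci. Comput. 33 (2011), 3333--3356.

\bibitem{Kr} I. M. Krichever, Spectral theory of two-dimensional periodic operators and its applications, Russian Math. Surveys 44:2 (1989), 145--225.

\bibitem{LW} B. Li, Y. Wu, An unfiltered low-regularity integrator for the KdV equation with solutions below $H^1$, arXiv:2206.09320.

\bibitem{RS} F. Rousset, K. Schratz, Convergence error estimates at low regularity for time discretizations of KdV, Pure Appl. Anal. 4 (2022), 127--152.

\bibitem{WP} S. Wahls, H. V. Poor, Fast numerical nonlinear Fourier transforms, IEEE Trans. Inform. Theory 61 (2015), 6957--6974.

\bibitem{WZ1} Y. Wu, X. Zhao, Optimal convergence of a second order low-regularity integrator for the KdV equation, arXiv:1910.07367.

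\bibitem{WZ} Y. Wu, X. Zhao, Embedded exponential-type low-regularity integrators for KdV equation under rough data, BIT 62 (2022); arXiv:2008.07053.

\end{thebibliography}

\end{document}
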